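\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{pp}[theo]{P}
\newtheorem{lem}[theo]{Lemma}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\C{\mathbb C}
\def\E{{\bf E}}\def\P{{\bf P}}
\def\e{\varepsilon}\def\Gr{\mathcal G}\def\hh{\mathfrak h}
\renewcommand{\Im}{\operatorname{Im}}\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Cov}{Cov}\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Random walks on directed planar graphs and the fluctuations of
lozenge tilings of multiply connected domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Take a uniformly random lozenge tiling of a large region with finitely many
holes. We prove that the heights of the holes are asymptotically discrete
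Gaussian, with precision matrix $\pi$ times the Dirichlet form of the harmonic
measures of the holes. The rest of the fluctuation converges to an independent
Gaussian free field in the Kenyon--Okounkov conformal structure. The essential
hypothesis is that a component of the liquid region has the topology of the
domain. The boundary may be rough and frozen regions are allowed. This proves the
conjectures of Kenyon--Okounkov and of Gorin for such domains. The proof writes
the covariance of the height as a positive combination of hitting probabilities
of non-reversible walks on planar graphs, and finds the limit of these
probabilities without assuming an invariance principle.
\end{abstract}

\section{Introduction}

Lawler, Schramm and Werner \cite{LSW} identified SLE$_2$ as the limit of planar
loop-erased random walk. Yadin and Yehudayoff \cite{YY} showed that on a directed
planar graph an invariance principle suffices. Suzuki \cite{Su} and Uchiyama
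\cite{U} treated the chordal case, where the dual walk and the behaviour of the
walk near the boundary come into play.

A principal source of directed planar graphs is the dimer model. By Kenyon and
Sheffield \cite{KS}, dimer configurations correspond to spanning trees of a
non-reversible walk, and the height function is the winding of its loop erasures.
This has led to proofs of conformal invariance \cite{K,BLR,La,CLR} in which either
the region is adapted to a walk constructed beforehand, or the walk is assumed to
be well behaved. When the region is given in advance, the walk is known only
implicitly and no invariance principle is available.

For a given region, Kenyon and Okounkov \cite{KO} predicted that the height
fluctuations converge to a Gaussian free field in a conformal structure determined
by the limit shape. For simply connected polygons see Petrov \cite{P} and the
recent work of Huang \cite{H}. If the region has holes, their heights are random
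too, and Gorin \cite[Lecture 24]{G} conjectured that they are discrete Gaussian.
Bufetov and Gorin \cite{BG} obtained the free field for a hexagon with a hole of
prescribed height. The closest result to ours is that of Borot, Gorin and Guionnet
\cite{BGG}, who treat domains glued from trapezoids. Discrete Gaussian components
have also been established on cylinders \cite{ARV,CD}, in Temperleyan domains
\cite{Ni} and for periodic Aztec diamonds \cite{BN}. All these results rely on a
special form of the boundary.

Our result (Theorem \ref{main}) is, informally, as follows. Suppose that the region
has $m\ge1$ holes, and that a component $L$ of the liquid region has the same
topology as the region. Let $\omega_a$ be the harmonic measure in $L$ of the $a$-th
hole, $Q_{ab}=\int_L\nabla\omega_a\cdot\nabla\omega_b$, and let $n_a$ be the height
of that hole. Then
\[
h-\E h\approx\pi^{-1/2}\,{\rm GFF}+\sum_a(n_a-\E n_a)\,\omega_a,\qquad
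\P(n=k)\approx{\rm const}\cdot e^{-\frac\pi2(k-\mu_N)\cdot Q(k-\mu_N)},
\]
and the two summands are asymptotically independent. The centre $\mu_N$ depends on
microscopic details of the boundary and we do not compute it. Nor do we treat holes
that the liquid region fails to separate.

The generating function of the height at a face $x$ has only negative zeros. Each
zero defines a walk on the faces, of the kind introduced in \cite{KS}, and
$\Cov(h(x),h(y))$ is a positive combination of the probabilities that these walks,
started at $y$, hit $x$. A length--area argument shows that the hitting
probabilities are asymptotically harmonic. Their boundary values come from the dual
walk: translations of the lattice give explicit excessive measures, which remain
positive up to an arbitrary boundary. An inequality between two consecutive zeros
then gives the discrete Gaussian law for one hole, and the FKG inequality extends it
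to several holes.

Several tools are adapted from elsewhere. The maps of Section 4 are those of T-graph
theory \cite{KS,K,CLR}; for areas as invariant measures see \cite{CLR,BaLR}. The use
of length and area follows the example of \cite{RS}. The induction in Lemma
\ref{real} is modelled on \cite{CS}, Lemmas \ref{nodal} and \ref{two} are planar
analogues of Sturm's oscillation theorems, and Lemma \ref{cum} is in the spirit of
\cite{MS}.

Section 2 gives the setting and the known results we use. Section 3 constructs the
walks and Section 4 studies them in the interior. The main theorem is stated and
proved in Section 5, apart from the boundary estimate, which occupies Section 6.

\section{Lozenge tilings and limit shapes}

\subsection{Regions and heights}
Label the black vertices, white vertices and hexagons of the hexagonal lattice by
the points of $\Z^3$ with coordinate sum $0$, $-1$ and $-2$ respectively. View them
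in the plane $\R^3/\R(1,1,1)$, with hexagons of unit area. A white vertex $p$ is
joined to $p+e_k$ by an edge of type $k$. A hexagon $q$ has white vertices $q+e_i$
and black vertices $q+e_i+e_j$, $i\ne j$. Indices are taken modulo $3$.

Let $G_N$ be a subgraph of diameter $O(N)$ which has a perfect matching; its perfect
matchings are the lozenge tilings of a region. Suppose that all its faces are
hexagons except $m+1$ of them. We call these the \emph{holes} $0,1,\dots,m$, the hole
$0$ being the unbounded face. The height $h(q)$ of a face is the signed number of
matched edges crossed by a fixed dual path from the hole $0$ to $q$. Another path
changes it by a constant. Signs are chosen so that entering a hexagon $q$ across
$\{q+e_i,q+e_i+e_{i-1}\}$ counts positively. Let $n=(n_1,\dots,n_m)$ be the heights
of the holes.

A \emph{tilt} $t$ at a face $q$ multiplies the weight of a matching by $e^{th(q)}$.
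It amounts to changing the edge weights along a dual path. Let $\P_N$ be the uniform
measure, or more generally the uniform measure with tilts $O(N)$ at the holes. We
assume the following.
\begin{itemize}
\item[(A1)] The closures of the holes, scaled by $1/N$, converge in the Hausdorff
metric of the sphere to disjoint sets $\Lambda_0,\dots,\Lambda_m$, none a single
point, whose union has connected complement $\Omega$.
\item[(A2)] The probabilities of the edges of type $k$ converge weakly in $\Omega$ to
a function $a_k$. (This always holds along a subsequence.)
\item[(A3)] The \emph{liquid region}, the open set where the $a_k$ are continuous and
positive, has a component $L$ such that each component of the complement of $L$
contains exactly one $\Lambda_a$.
\end{itemize}
We identify $y\in\Omega$ with the hexagon nearest to $Ny$. The end of $L$ facing the
hole $a$ is $\partial_aL$. A \emph{collar} of that hole is the part of the graph, or
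of $L$, between the hole and a smooth curve in $L$ parallel to $\partial_aL$.

After a deterministic term is subtracted, $h/N$ is locally Lipschitz, with a
deterministic monodromy around the holes. Its subsequential limits are called
\emph{profiles}. Their gradients lie in a triangle whose barycentric coordinates are
the three edge densities. The \emph{limit shape} is the profile with densities $a_k$.

\subsection{Standard results}
\begin{pp}[\cite{CKP}; see \cite{Ku} for holes]\label{ckp}
There is a continuous convex function $\sigma$ on the triangle with the following
property. Let tileable regions approximate a smooth domain $U$, and let their scaled
boundary heights converge to those of a profile $\hh$. Then the number of tilings
within $\e$ of $\hh$ is $\exp\{-N^2(\int_U\sigma(\nabla\hh)+o(1))\}$, as
$N\to\infty$ and then $\e\to0$.
\end{pp}

\begin{pp}[{\cite[Theorem 1.3 and Section 4]{DS}}]\label{ds}
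Let $\hh$ minimize $\int_U\sigma(\nabla\hh)$ for its boundary values. A point where
$\hh$ is not differentiable is joined to $\partial U$ by a segment in a lattice
direction along which $\hh$ has an extreme admissible slope. In the liquid region
$\hh$ is smooth, and $\min_ka_k\to0$ at boundary points of that region inside $U$.
\end{pp}

A \emph{shape} is a triple $\zeta\in\C^3$, up to a common factor, with
$\sum\zeta_k=0$ and $\Im u_k>0$, where $u_k=\zeta_{k-1}/\zeta_k$. For $y\in L$ let
$\zeta(y)$ be the triangle with angle $\pi a_k(y)$ opposite to the side $\zeta_k$. In
the Kenyon--Okounkov conformal structure, a function $F$ is holomorphic when
$\sum_k\zeta_k(y)\partial_kF=0$. Harmonic functions and Dirichlet forms on $L$ refer
to this structure unless we say otherwise.

\begin{pp}[\cite{KO}]\label{ko}
For a minimizer, the functions $u_k$ are holomorphic on $L$.
\end{pp}

\begin{pp}[\cite{A,KOS}]\label{local}
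For uniform tilings of regions approximating a disc, the local statistics at a liquid
point converge to those of the ergodic Gibbs measure with densities $a_k$. For this
measure, in the gauge with unit weights, the inverse Kasteleyn matrix between $q+e_k$
and the opposite vertex of the hexagon $q$ equals $-\Im u_k/\pi$.
\end{pp}

We also use Kasteleyn's theorem and the resulting determinantal formula for edge
probabilities \cite{G}.

\subsection{Two reductions}
\begin{lem}\label{conc}
The limit shape is a local minimizer. For each $\e>0$ and each compact subset of
$\Omega$ there is $c>0$ such that, with probability at least $1-e^{-cN^2}$, we have
$|h-\E_Nh|\le\e N$ on that subset and at the holes. With the same centring, this
remains true after finitely many further tilts $o(N)$. It also remains true after
deleting one black and one white vertex, if a matching is left.
\end{lem}
\begin{proof}
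When vertices are deleted we read heights along straight dual paths. Call a profile
likely if, along a subsequence, its neighbourhoods have probability $e^{-o(N^2)}$.
Tilts $o(N)$ do not affect this notion. It suffices to show that a likely profile
$\hh$ for $G_N$ equals any likely profile $\hh'$ for either graph. The difference
$\delta=\hh'-\hh$ is Lipschitz, constant on each $\Lambda_a$, and zero on
$\Lambda_0$. Call special its values on the $\Lambda_a$ and at the limits of the
deleted vertices.

If $\delta\not\equiv0$, choose $y$ at which $\hh,\hh'$ are differentiable,
$\nabla\delta\neq0$ and $\delta(y)$ is not special. Let $\chi$ be piecewise linear,
with $\chi(0)=0$ and $0\le\chi'<1$, constant near each special value, and with
different positive slopes on the two sides of $\delta(y)$. Choose a smooth
$U\Subset\Omega$ avoiding the deleted vertices, such that $\chi(\delta)$ is locally
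constant near the complement of $U$.

Condition on the dimers outside $U$, and compare $\hh$ with $\hh+\chi(\delta)$ and
$\hh'$ with $\hh'-\chi(\delta)$ by P \ref{ckp}. The shifted boundary heights are
attainable on the lattice, since $\chi(\delta)$ is constant along any path on which a
new profile has extreme slope. Neither replacement can decrease the cost, which is
$\int_U\sigma$ plus the linear term coming from the tilts. By convexity the sum of
the two costs does not increase. Hence $\hh$ and $\hh+\chi(\delta)$ are minimizers in
$U$. The latter is not differentiable at $y$. By P \ref{ds}, applied in a star-shaped
subdomain containing the lattice rays from $y$, the function $\chi(\delta)$ is
constant on a segment from $y$ to the vicinity of $\partial U$. This is a
contradiction. The same comparison with an arbitrary local competitor shows that the
unique likely profile is a local minimizer.
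\end{proof}

The proof also shows that prescribing the hole heights gives the same limit shape as
tilting the holes so that these are the mean heights. Under (A3) the required tilts
are $O(N)$: the hole heights can be moved by $\e N$ in every direction by a change
inside $L$, while the total entropy is $O(N^2)$.

No end of $L$ is a puncture. Indeed, $\zeta$ would have a nondegenerate limit there
by P \ref{ko}, so the end would also be a Euclidean puncture, contrary to (A1). Thus
$L$ is conformally a domain bounded by $m+1$ circles. Let $\Gr$ be its Dirichlet
Green function, with $-\Delta\Gr(x,\cdot)=\delta_x$. Let $\omega_a$ be the harmonic
measure of $\partial_aL$, and $Q_{ab}=(\omega_a,\omega_b)_\nabla$ for
$1\le a,b\le m$.

By conditioning outside a small disc, P \ref{local} applies at each point of $L$
which is away from the tilted hexagons. So all edges over a compact subset of $L$ have
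probability bounded below. Delete the edges that lie in no perfect matching, and let
$G$ be the component containing the bulk of $L$. We may replace $G_N$ by $G$.

The graph $G$ is \emph{elementary} \cite[Chapter 4]{LP}: it is $2$-connected, every
nonempty proper subset $X$ of one colour has more than $|X|$ neighbours, and deleting
any two vertices of opposite colours leaves a perfect matching. By (A3) the holes lie
in distinct faces of $G$, which we again call holes. The other faces are hexagons. For
otherwise the components inside such a face, together with $G$, are partially ordered
by the deleted edges (Dulmage--Mendelsohn). One of the inner components then has all
its outgoing edges at vertices of one colour, which is impossible for a balanced set
of vertices of degree three.

\section{Random walks on the faces}
In this section the edges of $G$ carry arbitrary positive weights.

\subsection{Zeros of the generating function}
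\begin{lem}\label{real}
Consider a plane bipartite multigraph with positive weights and at least one perfect
matching. The generating function $Z(z)$ of the height difference between two faces
has no zero in $\C\setminus(-\infty,0]$.
\end{lem}
\begin{proof}
We use induction on the number of vertices. Write $Z=\sum Z_i$ according to the edge
used at a vertex $v$, omitting terms that vanish identically. Each $Z_i$ is zero-free.
For $\lambda>0$, $Z_i+\lambda Z_j$ is the generating function of a graph in which $v$
has degree two. If the neighbours of $v$ are distinct, contract both edges and apply
the induction hypothesis. If they coincide, $Z_j/Z_i$ is a positive multiple of $1$,
$z$ or $1/z$. In both cases $Z_i/Z_j$ omits $(-\infty,0]$. So the arguments of the
$Z_i$, continued from the positive axis, differ pairwise by less than $\pi$. The $Z_i$
therefore lie in an open half-plane, and $Z\neq0$.
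\end{proof}

Fix a hole $o$ and a face $x\ne o$. Multiply the entries of a Kasteleyn matrix by
$z^{\pm1}$ along a dual path from $o$ to $x$. We get a matrix $K_z$ whose determinant
is the generating function of $h(x)-h(o)$, up to a monomial. We write its nonzero
zeros as $-e^{s_j}$ and call the $s_j$ the \emph{roots}. There are $O(N)$ of them.

\subsection{Null vectors and the associated walks}
Let $s$ be a root and $K=K_{-e^s}$. Let $f$ on black vertices and $g$ on white
vertices be real null vectors. The quantities $g(p)K(p,b)f(b)$ sum to zero at every
vertex. Summing them along dual paths from $o$, with the signs used for $h$, defines a
function $H=[f,g]$ on the faces, with $H(o)=0$.

A corner of a face at a white vertex $p$, between the edges $pb$ and $pb'$, is
\emph{positive} if $K(p,b)f(b)\,K(p,b')f(b')>0$.

\begin{lem}\label{nodal}
{\rm(a)} The vector $f$ is unique up to a factor and has no zero on the faces $x$ and
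$o$. These two faces have no positive corner. Any other face on which $f$ has no zero
has exactly one.

{\rm(b)} An arbitrarily small change of the weights makes $f$ and $g$ zero-free.

{\rm(c)} The roots are simple, and we can normalize $H(x)=1$. The function $H$
satisfies the maximum and minimum principles off $\{x,o\}$, so $0\le H\le1$.

{\rm(d)} Let $x$ be a hole or lie in a compact subset of $L$, and let $N$ be large.
Outside given collars of the holes other than $x$ and $o$, each zero of $f$ is
surrounded by three hexagons, on whose six other black vertices $f$ is nonzero and
alternates in sign.

The same statements hold for $g$, with the colours exchanged.
\end{lem}
\begin{proof}
(a) Let $G'$ be a component of the graph formed by the edges at the support of $f$.
Let it have $B'$ black vertices, $W'$ white vertices and $F'$ faces. A white vertex of
degree $d\in\{2,3\}$ in $G'$ has $d-2$ positive corners. By Euler's formula $G'$ has
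$F'-2-(W'-B')$ positive corners.

For a face $F$ of $G'$ let $c_F$ be its number of positive corners. Let $d_F$ be the
number of black minus the number of white vertices of $G$ inside $F$, and let $t_F$
count those of $x,o$ that lie in $F$. Then $\sum d_F=W'-B'$ and $\sum t_F=2$, so
\[ \sum_F(c_F+d_F+t_F-1)=0 .\]
Each term is even. For a face of $G$ this is Kasteleyn's sign rule, which the negative
value of $z$ reverses at $x$ and $o$, and it is preserved when edges and vertices are
deleted. A white vertex inside $F$ has all its neighbours inside $F$, so $d_F\ge1$ as
soon as $F$ contains a vertex. Hence
\begin{equation}\label{count} c_F+d_F+t_F=1\quad\text{for every }F.\end{equation}
In particular $x$ and $o$ are faces of $G'$. So there is only one component $G'$, and
no nonzero null vector vanishes at a vertex of $o$. This proves (a).

(b) A face $F$ with $d_F=1$ contains $l$ white and $l+1$ black vertices. After a
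generic small change of the weights at these white vertices, their equations have a
zero-free solution, by Hall's theorem. Add a small multiple of it to $f$, and restore
the equations at the white vertices of $G'$ by a small change of weights. Then do the
same for $g$.

(c) Suppose that $f,g$ are zero-free, and let $q\neq x,o$ have its positive corner at
$p$. Then $H(q)$ lies strictly between the values of $H$ at the two other faces at
$p$. This gives the maximum principle, which passes to the limit by (a) and (b). Since
$H\not\equiv0$, we get $H(x)\ne0$. As $H(x)=g\,(z\partial_zK_z)f$, the root is simple.

(d) If $d_F=1$, every perfect matching has exactly one edge leaving the interior of
$F$. If $F$ contains no hole, counting degrees shows that only three edges of $G$ leave
it. Then it contains a single vertex, and $c_F=0$ gives the alternation. If $F$
contains a hole, its boundary is macroscopic. This boundary cannot meet a given compact
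subset of $L$, where edge probabilities under $\P_N$ are bounded below. Since $G'$
joins $x$ to $o$, the face $F$ lies in a collar of that hole.
\end{proof}

When $f$ is zero-free, the proof of (c) describes a random walk on the faces. From $q$
it jumps across one of the two edges $pb$, $pb'$ of its positive corner, with
probabilities inversely proportional to $|K(p,b)f(b)|$ and $|K(p,b')f(b')|$. Then
$H(y)$ is the probability that the walk from $y$ hits $x$ before $o$. Write $H_j$ for
the function belonging to $s_j$.

\begin{prop}
For every face $y$,
\begin{equation}\label{cov}
\Cov\big(h(x)-h(o),\,h(y)-h(o)\big)=\sum_jw(s_j)H_j(y),\qquad
w(s)=\frac1{4\cosh^2(s/2)} .
\end{equation}
\end{prop}
\begin{proof}
The mean of $h(x)-h(o)$ is an integer plus $\sum_j(1+e^{s_j})^{-1}$. Under a tilt $t$
of $h(y)-h(o)$, the relation $g\,(dK)f=0$ gives $ds_j/dt=-H_j(y)$. Differentiate the
mean in $t$.
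\end{proof}
The roots with $|s_j|>2\log N$ contribute $o(1)$ to (\ref{cov}).

\subsection{Two consecutive roots}
Let $s<\tilde s$ be consecutive roots, with normalized $H=[f,g]$ and
$\tilde H=[\tilde f,\tilde g]$. Pass to the infinite cyclic cover of $G$ branched at
$x$ and $o$, which is a strip with sides $x$ and $o$. After a gauge change, $f$ and
$\tilde f$ solve the same equation there, and so do $g$ and $\tilde g$. Put
$H^+=[\tilde f,g]$ and $H^-=[f,\tilde g]$. A shift by one period to the right
multiplies $H^\pm$ by $e^{\pm(\tilde s-s)}$. In particular both vanish at $x$ and $o$.

\begin{lem}\label{two}
After changing the signs of $\tilde f$ and $\tilde g$ if necessary,
\[ H^\pm\ge0,\qquad H^+H^-\le\min\{H\tilde H,\ (1-H)(1-\tilde H)\}, \]
and $H^\pm$ satisfy the maximum principle off $\{x,o\}$.
\end{lem}
\begin{proof}
By Lemma \ref{nodal}(b) we may suppose that the four vectors are zero-free. By tilting
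we may suppose that $s<0<\tilde s$. The maximum principle follows as before.

On the $k$-fold cyclic cover, $k$ odd, the lift of $K_1$ is a Kasteleyn matrix. As
$k\to\infty$ its inverse converges to the kernel $R$ on the strip given by the Fourier
coefficients of $K_z^{-1}$ on $|z|=1$. By residues, $R(b,p)$ has leading term
$f(b)g(p)$ as $p$ tends to one end of the strip, and $-\tilde f(b)\tilde g(p)$ as $p$
tends to the other. The covariance of $h(y)$ and $h(y')$, with $y'$ far to the right,
thus has leading term $H^+(y)H^-(y')$. Covariances are nonnegative by (\ref{cov}), so
we may take $H^\pm\ge0$.

Next, a zero-free combination of $f$ and $\tilde f$ has exactly one positive corner in
each face other than $x,o$. Indeed, it is a local limit of combinations of two columns
of the inverse matrix on the $k$-fold cover, indexed by white vertices on $o$. We may
suppose these combinations zero-free by perturbing the weights. If that cover has $F$
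faces, Euler's formula leaves at most $(F-2)+2$ positive corners for the $F-1$ faces
other than $o$. Each has an odd number of them, hence exactly one. The same holds for
$g,\tilde g$. So for generic $\alpha,\mu>0$ the function
\[ F_\alpha=[\alpha\tilde f-f,\ g-\mu\tilde g]=\alpha(H^+-\mu\tilde H)+(\mu H^--H) \]
has no saddle: around each face other than $x,o$, the neighbours with a smaller value
form one arc, and those with a larger value form the complementary arc.

Suppose that $H^+H^->H\tilde H$ at $y$. Choose a generic $\mu$ for which both brackets
are positive at $y$. Note that $F_\alpha(o)=0>F_\alpha(x)$. Following increasing paths,
and passing to the limit for exceptional $\alpha$, we see that $y$ is joined to an end
of the strip within $\{F_\alpha>0\}$. This is the left end for small $\alpha$ and the
right end for large $\alpha$. Far to the right $\{F_\alpha>0\}=\{H^+>0\}$, and far to
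the left $\{F_\alpha>0\}=\{H^->0\}$. So both alternatives are open in $\alpha$, and for
some generic $\alpha$ both occur.

For this $\alpha$, the faces $x$ and $o$ lie in different components of
$\{F_\alpha\le0\}$. Add the other faces one at a time, in increasing order of
$F_\alpha$. In the absence of saddles no two components ever merge, which is absurd.
Thus $H^+H^-\le H\tilde H$. Exchanging $x$ and $o$ gives the other bound.
\end{proof}

\section{Interior estimates}
From now on the weights are those of $\P_N$, with bounded tilts at finitely many
hexagons that converge to distinct points of $L$. The face $x$ is a hole or one of
these hexagons, whose tilt may be zero. We call these hexagons \emph{marked}. All roots
considered are $o(N)$. Statements are made along arbitrary sequences of such data, and
are therefore uniform in them.

Locally, away from holes and marked hexagons, we use a gauge with unit weights. Then
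\begin{equation}\label{eq} f(p+e_1)+f(p+e_2)+f(p+e_3)=0 . \end{equation}
For each shape, $\zeta^b=\zeta_1^{b_1}\zeta_2^{b_2}\zeta_3^{b_3}$ solves (\ref{eq}).

\subsection{The signs of a null vector}
\begin{lem}\label{signs}
Let $b_k=b_0+k(e_1-e_2)$, $0\le k\le l$, be a row in a compact subset of $L$, at
distance at least $3$ from the marked hexagons. The number of $k$ with
$f(b_k)f(b_{k+1})>0$ is $\sum_ka_3(b_k/N)+o(N)$. The same holds in the other two
directions.
\end{lem}
\begin{proof}
By Lemma \ref{nodal}(d) the two neighbours of a zero in the row have opposite signs.
We count a zero with either sign, and may then perturb the weights so that $f$ is
zero-free. Fix a white vertex $w$ on $x$. Since $g(w)\ne0$, $f$ is proportional to the
cofactors of the row $w$ of $K$. Let $p_k$ be the white vertex between $b_k$ and
$b_{k+1}$. Take a dual path from $o$ to the start of the row, continued across the
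edges of type $3$ at $p_0,\dots,p_{k-1}$, which we count positively. Let $P_k(z)$ be
the generating function of the flux through this path for $G-w-b_k$, with tilt $s$ of
$h(x)-h(o)$.

Join $b_k$ and $b_{k+1}$ to a new white vertex in their common hexagon, with weights
$1$ and $\lambda>0$. In this graph without $w$, the heights of the new quadrilateral
and of the rest of the hexagon have generating functions $zP_k+\lambda P_{k+1}$ and
$P_k+\lambda P_{k+1}$, up to monomials. By Kasteleyn's theorem the first is, at $z=-1$,
a fixed multiple of $f(b_k)+\lambda f(b_{k+1})$. By Lemma \ref{real}, both
$\arg(P_{k+1}/P_k)$ and $\arg(P_{k+1}/zP_k)$ lie in $(-\pi,\pi)$ for $\Im z>0$. So the
integers $\nu_k=\pi^{-1}\arg P_k(-1+i0)$ satisfy $\nu_{k+1}-\nu_k\in\{0,1\}$, with the
value $1$ exactly when $f(b_k)f(b_{k+1})>0$.

Now $\nu_k$ is the order of $P_k$ at $0$ plus its number of zeros in $(-1,0)$. Up to
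$o(1)$, it lies between the mean fluxes under the tilts $\pm2\log N$. Lemma
\ref{conc} completes the proof.
\end{proof}

\subsection{A length--area argument}
The white vertices form a triangular lattice, with one triangle around each black
vertex and one in each hexagon. A \emph{T-map} is a piecewise affine map to $\C$ with
two properties. The triangles of the first kind have degenerate images. Those of the
second kind go to points, or to triangles of a fixed orientation with angles bounded
below. Let $B_R$ be a ball of this lattice. Put $\Psi(d)=\min(d,d^2)$, and let $d_q$ be
the perimeter of the image under $\log T$ of the triangle in $q$.

\begin{lem}\label{la}
Let $T$ be a zero-free T-map on $B_R$ with $\osc\arg T\le A\le cR$. Then, for
$1\le r\le R/4$,
\[ \osc_{B_{R/2}}\log T\le CA,\qquad \sum_{q\in B_{R/2}}\Psi(d_q)\le CA^2,\qquad
\osc_{B_r}\log T\le\frac{CA}{\sqrt{\log\frac Rr}}+\frac{CA^2}{r\log\frac Rr}. \]
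\end{lem}
\begin{proof}
For almost every $\rho$, the function $\arg T$ is monotone along the curves
$\{|T|=\rho\}$, and strictly so in the triangles of the second kind. So these curves
are not closed. Each of the $M(\rho)$ curves that meet $B_{R/2}$ crosses at least $cR$
such triangles. In half of these crossings $\arg T$ changes by at most $\delta=CA/R$.

Consider an arc of $\{|z|=\rho\}$ of angle at most $\delta$ that crosses a triangle. It
is within $C\delta\rho$ of a vertex, or it is nearly tangent to a side. For a given
triangle this happens for a set of $\rho$ of logarithmic measure at most $C\delta$.
Hence $cR\int M\,d\rho/\rho\le C\delta R^2$, that is, $\int M\,d\rho/\rho\le CA$. This
gives the first bound. It also bounds the area of $\log T(B_{R/2})$, with multiplicity,
by $CA^2$. The image of the triangle in $q$ has area at least $c\Psi(d_q)$, which gives
the second bound.

For some $r'\in[r,R/2]$, the sum of $\Psi(d_q)$ along $\partial B_{r'}$ is at most
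$CA^2/(r'\log\frac Rr)$. By Cauchy--Schwarz, the length of $\log T(\partial B_{r'})$
obeys the third bound. Since $\log T$ preserves orientation, $\log T(B_{r'})$ lies in
the convex hull of this curve.
\end{proof}

For a shape $\zeta$, define $T_\zeta(p)\in\C$ by requiring
$f(b)=\Re(T_\zeta(p)\zeta^b)$ at the three neighbours $b$ of $p$. The three values
around a black vertex are collinear. In a hexagon $q$, the difference
$T_\zeta(q+e_i)-T_\zeta(q+e_j)$ is a real multiple of $i/(\zeta^q\zeta_i\zeta_j)$. The
three differences sum to zero, so they equal $\kappa\zeta_k$, for cyclic $(i,j,k)$ and
one $\kappa\in\C$. Thus $T_\zeta$ is a T-map, and
\begin{equation}\label{cr} \textstyle\sum_i\zeta_iT_\zeta(q+e_i)=0 .\end{equation}
The numbers $\zeta_i\zeta_j$ satisfy a linear relation with positive coefficients. So
the image of the triangle in $q$ contains $0$ only if the three values of $f$ on $q$ are
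all $\ge0$ or all $\le0$. By Lemma \ref{nodal}, $T_\zeta$ is zero-free.

Follow $\arg(T_\zeta(p)\zeta^b)$ along a row. It crosses $\pi/2+\pi\Z$ once for each
change of sign of $f$, always in the same direction. Let $\alpha_3$ be the angle of
$\zeta$ opposite to $\zeta_3$. Then, along a row of length $l$,
\begin{equation}\label{arg}
\text{increment of }\arg T_\zeta=l\alpha_3-\pi\,\#\{k:f(b_k)f(b_{k+1})>0\}+O(1).
\end{equation}
In particular, changing $\zeta$ slightly changes $\arg T_\zeta$ by a linear function, up
to $O(1)$, and every small linear function arises in this way.

We consider two kinds of balls. For a ball without marked hexagons put
$\theta=\arg T_\zeta$ and $\ell=1$. For a ball centred at the marked hexagon $x$ put
$\ell=(1+|s|)\log R$. In that case $T_\zeta$ has a real monodromy, and we let $\theta$
be $\arg T_\zeta$ minus the bounded multiple of $\arg(\cdot-x)$ that makes it
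single-valued. Put $e(\zeta,R)=\osc_{B_R}\theta$.

\begin{lem}\label{decay}
For each compact set of shapes there are $\lambda\in(0,1)$, $\e_0$ and $A_0$ with the
following property. If $e(\zeta,R)\le A$ and $A_0\ell\le A\le\e_0R$, then
$e(\zeta',\lambda R)\le\lambda A/2$ for some $\zeta'$ with $|\zeta'-\zeta|\le CA/R$.
\end{lem}
\begin{proof}
We first show that for a ball centred at $x$,
\begin{equation}\label{mp}
\osc_{B_R}\theta\le\osc_{\partial B_R}\theta+C\ell .
\end{equation}
Let $I$ be an interval of length $M$ in the range of $\theta$, avoiding the values taken
next to $x$ and on $\partial B_R$. Let $\theta_I$ be $\theta$ truncated to $I$. By
Stokes' theorem, $|\int d\log|T|\wedge d\theta_I|\le C(1+|s|)M$.

Compute this integral along the curves $\{|T|=\rho\}$, in steps that cross one triangle
of each kind. At distance $r$ from $x$, a step in which $\arg T$ increases by $\gamma$
increases $\theta$ by $\gamma+O(1/r)$. As in Lemma \ref{la}, the steps with
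$\gamma\le C/r$ contribute $O(r^{-2})$ per triangle, hence $O(\log R)$ in all. The other
steps contribute nonnegatively, and at least $\gamma/2$ where $\theta\in I$. So the sum
of $\Psi(d_q)$ over the triangles where $\theta$ is well inside $I$ is at most
$C(1+|s|)M+C\log R$. The oscillation of $\theta$ on a triangle is at most
$C\min(d_q,1)+C/r$, and effective resistances in $B_R$ are $O(\log R)$. Therefore
$(M-C)_+^2\le C\log R\,((1+|s|)M+\log R)$, which gives (\ref{mp}).

Now take a sequence with $A/\ell\to\infty$ and $A/R\to0$. Rescale the ball to unit size
and consider $U=A^{-1}\log T_\zeta$, up to a constant. By Lemma \ref{la} a subsequence
converges locally uniformly, away from $x$ in the marked case. By (\ref{cr}) and Taylor's
formula, $|\sum_i\zeta_i\log T_\zeta(q+e_i)|\le C\Psi(d_q)$. Summing against a smooth
function, and using $A^2=o(AR)$, we see that the limit satisfies
$\sum\zeta_i\partial_iU=0$. Its imaginary part is bounded, so it extends harmonically
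across $x$. It is thus within $C\lambda^2$ of an affine function on the ball of radius
$\lambda$. Absorb this function into a change of $\zeta$ by (\ref{arg}), and use
(\ref{mp}) in the marked case. For small $\lambda$ the conclusion holds along the
subsequence, which proves the lemma.
\end{proof}

\begin{prop}\label{wave}
If $p_N/N$ tends to an unmarked point $y\in L$, there are $c_N,c_N'\in\C\setminus\{0\}$
such that, within any bounded distance of $p_N$,
\begin{equation}\label{exp}
f(b)=\Re(c_N\zeta^{b-p_N})+o(|c_N|),\qquad
g(p)=\Re(c'_N\zeta^{p_N-p})+o(|c'_N|),\qquad \zeta=\zeta(y).
\end{equation}
If $x$ is a hexagon and $|s|\le2\log N$, the same holds with $\zeta=\zeta(x)$ for
$N^{1/4}\le|p_N-x|\le\e N$, with a relative error that tends to $0$ as $N\to\infty$ and
then $\e\to0$.
\end{prop}
\begin{proof}
Fix $\eta>0$. By Lemma \ref{signs} and (\ref{arg}), $e(\zeta(y),R)\le\eta R$ on a small
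macroscopic ball around $p_N$. Iterate Lemma \ref{decay} until $A<A_0$. The ratio $A/R$
is halved at each step, so the shape moves by $O(\eta)$ in all, and the final radius
tends to infinity. By the third bound of Lemma \ref{la}, $T$ is asymptotically constant
near $p_N$. Let $\eta\to0$. The statement for $g$ follows by the reflection
$p\mapsto-p$.

Near $x$, first iterate on the balls centred at $x$, replacing $A$ by $\max(A,A_0\ell)$
at each step, down to radius $N^{1/4}$. Then continue on unmarked balls.
\end{proof}

\subsection{Convergence of the hitting probabilities}
Put $S_kf(b)=f(b+e_{k-1}-e_k)$, $S=S_2$ and $u=u_2$. Away from holes and marked
hexagons, $Sf$ also solves (\ref{eq}). So $H'=[Sf,g]$ is defined locally, up to a
constant.

\begin{prop}\label{harm}
Let $y_0\in L$ be unmarked. The functions $H/H(y_0)$ are precompact for locally uniform
convergence on $L\setminus\{x\}$, and their limits are positive and harmonic. Away from
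marked points, $H/H(y_0)$ and $H'/H(y_0)$ have locally bounded Dirichlet energy, and in
the limit
\begin{equation}\label{conj} dH'=\Re u\,dH-\Im u\,{*dH}. \end{equation}
The same holds for $H^\pm$ on the cover. If $x$ is a hexagon and $|s|\le2\log N$, then
\begin{equation}\label{diag}
H(y)\le C(N/|y-x|)^{1/4}H(y_0)\qquad\text{for }|y-x|\ge N^{1/3}.
\end{equation}
\end{prop}
\begin{proof}
By (\ref{exp}), the increment of $H$ across an edge of type $k$ is
$\pm\frac12\Re(c_Nc_N'\zeta_k)$, plus a term involving the nontrivial character
$\zeta^p/\bar\zeta^p$, plus a smaller error. Mollify $H$ and $H'$ on a scale that tends
to infinity slowly. Then
\begin{equation}\label{grad}
dH=\Re\phi+o(|\phi|),\qquad dH'=\Re(u\phi)+o(|\phi|),\qquad|\phi|\asymp|c_Nc'_N|,
\end{equation}
where $\phi$ is a form of type $(1,0)$. So $dH'=\mathcal A_N\,dH$, with
$\mathcal A_N\to\Re u-\Im u\,*$ locally uniformly. As $dH'$ is closed, this is a
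uniformly elliptic equation in divergence form for $H\ge0$.

The Harnack, H\"older and Caccioppoli inequalities give compactness and the energy
bounds, for the unmollified functions as well. The mollified gradients converge strongly
in $L^2_{\rm loc}$, because the coefficients converge uniformly. In the limit
(\ref{conj}) holds. Since $u$ is holomorphic, its exterior derivative reads
$\Im u\;d{*dH}=0$. Marked points other than $x$ are removable by the maximum principle.

For $N^{1/4}\le|y-x|\le\e N$ the coefficients are as close to constants as we wish.
Positive harmonic functions on the punctured plane are constant. By compactness, the
maximum of $H$ on a circle around $x$ therefore grows by a factor at most $2^{1/4}$ when
the radius is halved, except near the ends of this range. This gives (\ref{diag}).
\end{proof}

The following estimate is proved in Section 6.

\begin{prop}\label{bdry}
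Every limit of $H/H(y_0)$ tends to zero at $\partial_oL$.
\end{prop}

\section{Scaling limit}
Put $\varphi_N(q)=h(q)-\E h(q)-\sum_a\omega_a(q/N)(n_a-\E n_a)$, and pair it with
$\psi\in C_c^\infty(L)$ by $N^{-2}\sum_q\psi(q/N)\varphi_N(q)$. Let $\varphi$ be the
centred Gaussian field on $L$ with covariance $\Gr/\pi$.

\begin{theo}\label{main}
Suppose that {\rm(A1)--(A3)} hold.

{\rm(i)} There are $\mu_N\in\R^m$ such that the total variation distance between the law
of $n$ and the probability measure on $\Z^m$ proportional to
$\exp\{-\frac\pi2(k-\mu_N)\cdot Q(k-\mu_N)\}$ tends to zero.

{\rm(ii)} The field $\varphi_N$, paired with finitely many test functions, converges to
$\varphi$ in law and in moments. It is asymptotically independent of $n$.

{\rm(iii)} If the hole heights are prescribed, and {\rm(A1)--(A3)} hold for the
conditioned measures, then $h-\E h$ converges to $\varphi$ in the same sense.
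\end{theo}

\subsection{Spacing of the roots and the covariance}
\begin{prop}\label{space}
If $x$ is a hole, the gaps between consecutive roots $o(N)$ are bounded below. Hence
$\Var n_a=O(1)$. If $m=1$, then Theorem \ref{main}{\rm(i)} holds.
\end{prop}
\begin{proof}
Apply Propositions \ref{harm} and \ref{bdry} to $H$ and, with $x$ and $o$ exchanged, to
$1-H$. Both normalized limits are nonconstant. So $H(y_0)$ and $1-H(y_0)$ are both
comparable to the oscillation of $H$ on a fixed disc. Along a subsequence, $H$ itself
therefore converges to a harmonic function equal to $0$ on $\partial_oL$ and to $1$ on
$\partial_xL$. The same is true of $\tilde H$.

By (\ref{grad}), the mollified gradients satisfy
$|\nabla H^+||\nabla H^-|\asymp|\nabla H||\nabla\tilde H|$. Integrating over a disc and
using the energy bounds, we get $H^+(y_0)H^-(y_0)\ge c$. By Lemma \ref{two}, the limits of
$H^\pm/H^\pm(y_0)$ have a product that vanishes quadratically at $\partial_oL$ and
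$\partial_xL$. A positive harmonic function vanishes at most linearly, so each of them
vanishes there.

Let $\delta=\lim(\tilde s-s)$, which is finite by Harnack's inequality. The limit of
$H^+/H^+(y_0)$ has monodromy $e^\delta$. If $\delta=0$, it is a positive harmonic function
on $L$. By the maximum principle for $H^+$ in the collars of the other holes, it attains
its maximum inside $L$, which is impossible. So $\delta>0$, and (\ref{cov}) bounds
$\Var n_a$.

Let $m=1$. The cover of $L$ is the strip $0<\omega_1<1$, and the conjugate $\omega_1^*$
has period $Q_{11}$. The limit must be a multiple of $e^{\pi\omega_1^*}\sin\pi\omega_1$,
so $\delta=\pi Q_{11}$. Moreover there is no gap of length $cN$ starting within $o(N)$ of
the origin. Otherwise, by (\ref{cov}), the same limit shape would minimize the cost for
two different linear terms. That is impossible, since the cost is differentiable in the
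direction of a smooth function that changes from $0$ to $1$ inside $L$. So the roots near
$0$ approach an arithmetic progression with difference $\pi Q_{11}$. Jacobi's triple
product identity now gives (i).
\end{proof}

\begin{prop}\label{green}
Uniformly for bounded tilts at the holes and at the marked hexagons, and for $x,y$
tending to distinct points of $L$,
\[ \Cov(\varphi_N(x),\varphi_N(y))\to\Gr(x,y)/\pi,\qquad\Cov(\varphi_N(y),n_a)\to0 .\]
\end{prop}
\begin{proof}
{\it Step 1.} Let $C_{x,o}(y)$ denote the covariance (\ref{cov}). Up to $o(1)$, it is a
positive combination of functions to which Propositions \ref{harm} and \ref{bdry} apply.
For each hole $a$,
\[ \Cov(h(x),h(y))-\Cov(h(x),h(a))=C_{x,a}(y)-C_{0,a}(y). \]
If $x$ is a hole, all terms are bounded by Proposition \ref{space}. So
$\Cov(h(x),h(\cdot))$ is asymptotically harmonic with boundary values $\Cov(h(x),h(a))$,
which is the second assertion. If $x$ is a hexagon, we get in the same way
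\[ \Cov(h(x),h(y))=\kappa_N\Gr(x,y)+\sum_a\omega_a(y)\Cov(h(x),n_a)+o(1+\kappa_N) \]
for some $\kappa_N\ge0$. It remains to show that $\kappa_N\to1/\pi$. By the symmetry of
the covariance we may suppose that the tilt at $x$ is zero.

{\it Step 2.} Let $\Pi_j$ be the absolute value of the period of $[Sf_j,g_j]$ around $x$.
By (\ref{conj}),
\begin{equation}\label{flux}
\sum_{|s_j|\le2\log N}w(s_j)\Pi_j=\kappa_N\Im u(x)+o(1+\kappa_N).
\end{equation}
Let $p=x+e_2$, and let $b^*=x+e_1+e_3$ be the opposite vertex. Let the dual path defining
$K_z$ enter $x$ across $\{x+e_1,b^*\}$. Transport $f$ from $b+e_1-e_2$ to $b$ through
their common neighbour to define $Sf$. Near $x$, the function $KSf$ vanishes except at $p$,
where it equals $(1-z)f(b^*)$. Thus $\Pi_j=(1+e^{s_j})\gamma_j$, where
$\gamma_j=f_j(b^*)g_j(p)$. This number is positive, as one sees by writing the inequality
$H_j\le H_j(x)$ across the three edges from $p$ to $b^*$.

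By Kasteleyn's theorem, $M_2(z)=-K_z^{-1}(b^*,p)\ge0$ for $z>0$. Define $M_1$ and $M_3$ by
rotation. Call an edge of $x$ \emph{up} if it counts positively on entering $x$, and
\emph{down} otherwise. The two halves of the hexagon between $p$ and $b^*$ consist of edges
$(e,e',e'')$ that are down, up, down, and $(\bar e,\bar e',\bar e'')$ that are up, down,
up. Under the tilt $\log z$ at $x$, the determinantal formula gives
\begin{equation}\label{edges}
\P(e')M_2=\Cov(1_e,1_{e''}),\qquad z\,\P(\bar e')M_2=\Cov(1_{\bar e},1_{\bar e''}).
\end{equation}
Since $H_j\le1$, up edges become more likely as $z$ grows, and down edges less likely. At
$z=1$ all six probabilities are bounded below. So $M_2$ is bounded at infinity and $zM_2$
is bounded at $0$, whence
\[ M_2(z)=c+\frac{c'}z+\sum_j\frac{\gamma_je^{s_j}}{z+e^{s_j}},\qquad c,c'\ge0 .\]
At $z=1$ the $j$-th term is $w(s_j)\Pi_j$. Hence the left side of (\ref{flux}) differs from
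$M_2(1)$ by at most $2M_2(N^2)+2N^{-2}M_2(N^{-2})$.

Each covariance in (\ref{edges}) is at most the probability of either of its edges.
Combining the identities for two different diagonals gives $M_kM_l\le C/z$, for $k\ne l$
and all $z>0$. So for at least one $k$, both $M_k(N^2)$ and $N^{-2}M_k(N^{-2})$ are
$O(1/N)$. Use (\ref{flux}) with $S_k$ in place of $S$. By (\ref{edges}) and P
\ref{local}, $M_k(1)\to\Im u_k(x)/\pi$. Therefore $\kappa_N\to1/\pi$.
\end{proof}

\subsection{Convergence of the field}
\begin{lem}\label{cum}
Let $X=\sum_q\psi_qh(q)$ with $\sum|\psi_q|\le1$. For $k\ge2$, the $k$-th cumulant of $X$
is at most $k!\,\Var X$ in absolute value.
\end{lem}
\begin{proof}
Superpose two independent matchings. Given the resulting loops $\ell$, their orientations
are independent and fair. Let $\psi(\ell)$ be the sum of the $\psi_q$ inside $\ell$, and
$M(\lambda)=\E e^{\lambda X}$. Then
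\[ |M(t+i\theta)|^2=\E\Big[e^{t(X+X')}\prod_\ell\cos(\theta\psi(\ell))\Big]. \]
This is positive and nonincreasing for $0\le\theta<\pi/2$. So $M'/M=\sum_kb_k\lambda^k$ is
analytic on the closed unit disc, with nonnegative imaginary part on its upper half. From
$|\sin k\alpha|\le k\sin\alpha$ on $[0,\pi]$ we get $|b_k|\le kb_1$.
\end{proof}

\noindent{\it Proof of Theorem \ref{main}{\rm(ii)}.}
Let $\mathcal L(t)=\log\E\exp\sum t_ih(x_i)$, where the $x_i$ are the holes $1,\dots,m$ and
finitely many hexagons tending to distinct points of $L$. The derivatives
$\partial_i\partial_j\mathcal L$, $i\neq j$, are locally bounded by Propositions
\ref{space} and \ref{green}. In (\ref{cov}) a tilt at $x$ only translates the roots, and
$|w^{(k)}|\le C_kw$. Hence
$|\partial_i^{k+1}\partial_j\mathcal L|\le C_k\,\partial_i\partial_j\mathcal L$.

It follows that all pure derivatives of $\mathcal L(t)-\sum_i\mathcal L(t_ie_i)$ are locally
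bounded. Since $\sum_i\partial_i^{2k}$ is elliptic, so are the mixed ones. The terms
$\mathcal L(t_ie_i)$ belonging to holes have bounded derivatives of order two and higher. We
may therefore differentiate Proposition \ref{green} in $t$. Consequently every joint cumulant
of the $n_a$ and of values of $\varphi_N$ at separated points, involving at least one such
value, tends to zero, except for the covariance of two such values.

To control the diagonals, divide the supports of the test functions into boxes of side
$\delta N$. By (\ref{diag}), and by the bound $\Cov\le CN$ at distances less than $N^{1/3}$,
an average of $\varphi_N$ with bounded weights over a box has variance
$O(\delta^{-1/4})+o(1)$. By Lemma \ref{cum} and polarization, the same bound holds for joint
cumulants of such averages and the $n_a$. Tuples containing two equal or adjacent boxes form
a fraction $O(\delta^2)$ of all tuples. Letting $N\to\infty$ and then $\delta\to0$ proves
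(ii). \qed

\subsection{The heights of the holes}
Let $D$ be a collar of the hole $a\ge1$, or the part of such a collar between two smooth
curves. Let $\omega_D$ be harmonic in $D\cap L$, equal to $1$ on the side of the hole $a$ and
to $0$ on the other side. Put $Q_D=\|\omega_D\|^2_\nabla$. Given the heights outside $D$, let
$Z_D^k$ be the number of ways to fill $D$ after all heights on the side of the hole $a$ are
raised by $k$. Call the heights outside $D$ \emph{good} if they are within $o(N)$ of their
means near $\partial D$, the rate being so slow that this has probability tending to one.
Theorem \ref{main}(i) for one hole gives, uniformly over good heights,
\begin{equation}\label{ann} Z_D^{1}Z_D^{-1}/(Z_D^0)^2\to e^{-\pi Q_D}.\end{equation}

\noindent{\it Proof of Theorem \ref{main}{\rm(iii)}.}
Consider the conditional probabilities, given the dimers outside $D$, of the values
$n\pm e_a$, divided by that of the actual value $n$. Both ratios have mean at most one, and
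their product is given by (\ref{ann}). So both are bounded below in probability. Since
$n-\E n$ is tight, every value within bounded distance of $\E n$ has probability bounded
below. Now tilt the holes so that the prescribed heights are the means, as after Lemma
\ref{conc}, and condition in (ii). \qed

\medskip
\noindent{\it Proof of Theorem \ref{main}{\rm(i)}.}
Let $Z(k)$ be the number of tilings with $n=k$, let $\P^k$ be the uniform measure on them,
and put $c_a(k)=Z(k+e_a)/Z(k)$. By tightness it suffices to show that, for $k$ within bounded
distance of $\E n$,
\begin{equation}\label{goal} c_a(k+e_b)/c_a(k)\to e^{-\pi Q_{ab}}.\end{equation}
Under $\P^k$ put $Y_D=Z_D^1/(Z_D^0c_a(k))$. Up to an error $o(1)$ in total variation, this is
the density of $\P^{k+e_a}$ with respect to $\P^k$ on the dimers outside $D$. By (\ref{ann}),
\begin{equation}\label{second}
\E^k[Y_D^2;\,{\rm good}]\le(e^{\pi Q_D}+o(1))\,c_a(k+e_a)/c_a(k)=O(1).
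\end{equation}
So $Y_D$ is uniformly integrable. Pass to a subsequence along which $\varphi_N$ and the
countably many variables used below converge jointly in law. We keep the same letters for the
limits.

{\it Step 1.} By (ii), $\varphi_N$ converges to $\varphi$ under both $\P^k$ and
$\P^{k+e_a}$. So weighting by $Y_D$ shifts the field outside $D$ by $\omega_a-\omega_D$. By
the Cameron--Martin formula, the conditional expectation of $Y_D$ given the field outside $D$
is
\[ \rho_D=\exp\Big\{\pi(\omega_a-\omega_D,\varphi)_\nabla
-\frac\pi2\|\omega_a-\omega_D\|_\nabla^2\Big\},\qquad \E\rho_D^2=e^{\pi(Q_D-Q_{aa})}. \]
If $m=1$, then (\ref{goal}) is known, and (\ref{second}) gives $\E Y_D^2\le\E\rho_D^2$. Hence
$Y_D=\rho_D$.

For general $m$, let $D$ lie in a larger collar $D'$, and apply this result conditionally on
the outside of $D'$. By (iii), the conditionally centred field converges to a free field in
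$D'$ that is independent of all variables determined outside $D'$. The remainder has the law
of the harmonic extension of the outside field, jointly with that field, and so equals it. We
obtain $Y_D/Y_{D'}=\rho_D/\rho_{D'}$. Thus $\xi=Y_D/\rho_D$ does not depend on $D$.

{\it Step 2.} We show that $\xi=1$. Fix a collar $D'$, and let $\Gamma$ be a curve in it close
to $\partial_aL$. Let $D$ be the part of $D'$ beyond $\Gamma$. Let $X$ be the conditional
expectation of $Y_D$ given the heights between the hole and $\Gamma$. Up to $o(1)$ in $L^1$ and
a constant factor, $X$ is the number of tilings beyond $\Gamma$ when the heights on $\Gamma$
are raised by one, divided by the number when they are not.

By the Ahlswede--Daykin inequality, the number of tilings is log-supermodular in the boundary
heights. It is also invariant under adding a constant to all of them. So $X$ is a decreasing
and $Y_{D'}$ an increasing function of the heights. The FKG inequality for $\P^k$ gives
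\[ \Cov(\arctan X,\arctan Y_{D'})\le0 .\]

The variable $\xi$ can be computed in a collar inside $\Gamma$. By (iii) for the region beyond
$\Gamma$, the conditionally centred field there converges to a free field independent of
$(\xi,X)$. As $\Gamma\to\partial_aL$, this field tends to $\varphi$, so $\xi$ is independent of
$\varphi$. Also $X=\xi\rho$, where $\rho$ is given by the formula for $\rho_D$ with $\omega_D$
replaced by the harmonic measure of $\Gamma$ in the part of $L$ beyond $\Gamma$. This function,
extended by $1$, tends to $\omega_a$ in the Dirichlet norm, so $\rho\to1$. Therefore
\[ \Cov\big(\arctan\xi,\ \arctan(\xi\rho_{D'})\big)\le0, \]
with $\rho_{D'}>0$ independent of $\xi$. This forces $\xi$ to be constant, and $\xi=1$ because
$\E Y_{D'}=1$.

{\it Step 3.} Take $D$ around the hole $a$ and $D'$ around the hole $b$, with disjoint closures.
The law of $Z_D^1/Z_D^0$ under $\P^{k+e_b}$ is asymptotically its law under $\P^k$ weighted by
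$Y_{D'}$. This weight multiplies $\rho_D$ by
\[ \exp\{\pi(\omega_a-\omega_D,\omega_b-\omega_{D'})_\nabla\}=e^{-\pi Q_{ab}} .\]
So under $\P^{k+e_b}$ the ratio $Z_D^1/Z_D^0$ is asymptotically distributed as
$c_a(k)e^{-\pi Q_{ab}}\rho_D$. By Step 2 for $k+e_b$, it is also asymptotically distributed as
$c_a(k+e_b)\rho_D$. This proves (\ref{goal}). \qed

\section{Hitting probabilities near the boundary}
We now prove Proposition \ref{bdry}. Normalize $H(y_0)=1$ and pass to a convergent subsequence.
Fix a collar of $o$ without marked hexagons. Choose it so that its part in $L$ is conformally a
cylinder $\{0<t<t_0\}$, with $\partial_oL$ at $t=0$. Section 4 tells us nothing about the part of
the graph between $L$ and $o$. We control that part by excessive measures.

We first remove the zeros of $f$ from the collar. A nonzero combination of rows of $K$ at white
vertices of degree three has at least two nonzero entries, as one sees at the extreme points of
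its support. So there is a zero-free function solving the equations at all such vertices. Add
$\e$ times this function to $f$ on a slightly larger collar. By Lemma \ref{nodal}(a),(d), the sum
is a null vector after the weights are changed by $O(\e)$, at the white vertices of degree two on
$o$ and along the edge of the larger collar. Then $g$ and $H$ change by $O(\e)$. Since $f$ has no
zero on $o$, for fixed $N$ this causes errors $O(\e)$ in the inequalities below. We let $\e\to0$
before $N\to\infty$, and do not display these errors.

For a corner of a face $q$ at a white vertex $p$, between $b$ and $b'$, put
$c(p,q)=1/(f(b)f(b'))$. For $X$ on faces and $Y$ on white vertices put
\[ \mathcal DX(p)=-\sum_qc(p,q)X(q),\qquad \nu_Y(q)=\sum_pc(p,q)Y(p), \]
so that
\begin{equation}\label{dual} \sum_pY\,\mathcal DX+\sum_qX\,\nu_Y=0 .\end{equation}
At vertices of degree three, $\mathcal D$ is the generator of the walk of Section 3. The inequality
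$\nu_Y\ge0$ says that $Y$ is superharmonic for the dual walk. It is preserved by concave,
nondecreasing, positively homogeneous functions of several such $Y$. If $v\ge0$ is convex and
$v(0)=0$, then $\mathcal Dv(H)\ge0$ at every white vertex. A direct computation gives
$\mathcal D(H^2)=g^2$.

Let $p$ be white and $\{i,j,k\}=\{1,2,3\}$. Put $f_i=f(p+e_i)$ if that edge is in $G$, and $f_i=0$
otherwise. Let $f_k^*$ be the value of $f$ at the vertex opposite to $p$ in the lattice hexagon
$p-e_k$, if $G$ joins the two along that hexagon, and $0$ otherwise. Define
\[ \tau_k(p)=-f_if_j-f_k^*(f_i+f_j). \]
Away from the boundary, $\tau_k$ is the Wronskian $f_1(S_kf)_2-f_2(S_kf)_1$. It then equals
$\Delta(p-e_k)$, where $-\Delta(q)$ is the second elementary symmetric function of the three values
of $f$ on $q$. By (\ref{exp}), on compact subsets of $L$ the vector $\tau=(\tau_k)$ is positive and
asymptotically proportional to $(\Im u_k)$.

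\begin{lem}\label{turan}
Throughout the collar, $\nu_{\tau_k}\ge0$ at hexagons and $\tau_k\ge0$. At hexagons not adjacent to
$o$ we have $\nu_{\tau_k}=0$.
\end{lem}
\begin{proof}
Take $k=2$ and a hexagon $q$. Let $\alpha,\beta,\gamma$ be the values of $f$ at $q+e_1+e_2$,
$b=q+e_1+e_3$ and $q+e_2+e_3$. By (\ref{eq}), the values of $\tau_2$ at $q+e_1$, $q+e_2$, $q+e_3$
are
\[ \beta(\alpha+\beta)+\alpha f^*,\qquad-\alpha\beta-\beta\gamma-\alpha\gamma,\qquad
\beta(\gamma+\beta)+\gamma f^{**}, \]
where $f^*=f_2^*(q+e_1)$ and $f^{**}=f_2^*(q+e_3)$. Therefore
\[ \nu_{\tau_2}(q)=(\beta+f^*+f^{**})/\beta .\]
Each of $f^*,f^{**}$ is zero, or is reached through the third edge at $b$, or is reached only the
other way round its hexagon. In the last case it has the sign of $\beta$, because $f$ alternates in
sign along $o$. If the third edge at $b$ is in $G$, then $\beta$ and the values reached through that
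edge sum to zero by (\ref{eq}). In every case $\nu_{\tau_2}(q)\ge0$, with equality away from $o$.

The alternation along $o$ also gives $\tau_k\ge0$ at white vertices of degree two. So
$Y=\min(\tau_k,0)$ vanishes there and near $t=t_0$. Extend it by zero; then $\nu_Y\ge0$ at hexagons.
Apply (\ref{dual}) with $X=\max H^2-H^2$ off $o$ and $X(o)=0$. At vertices of degree three
$\mathcal DX\le-g^2$, so $\sum|Y|g^2\le0$. Thus $\tau_k\ge0$ wherever $g\ne0$. If $g(p)=0$, take the
hexagon containing the positive corner at $p$. At its two other white vertices $g\neq0$, by Lemma
\ref{nodal}(d). Then $\nu_{\tau_k}\ge0$ gives $\tau_k(p)\ge0$.
\end{proof}

Let $\Phi:\R^3\to\R$ be concave, nondecreasing and positively homogeneous. Let $v\ge0$ be smooth and
convex, with $v(0)=0$. Give to white vertices and hexagons the \emph{masses}
\[ \Phi(\tau(p))\,\mathcal Dv(H)(p)\ge0,\qquad v(H(q))\,\nu_{\Phi(\tau)}(q)\ge0 .\]
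On $L$ write $\Phi_*=\Phi(\Im u_1,\Im u_2,\Im u_3)$, which is superharmonic. For a function $V$ on
the cylinder put
\[ J[V](t)=\oint_t(\Phi_*\partial_tV-V\partial_t\Phi_*). \]

\begin{lem}\label{mass}
Let $0<t_1<t_2<t_0$, and let $\Phi$ be smooth near the values of $(\Im u_k)$ on $[t_1,t_2]$. Then the
total mass between $o$ and the circle $t_1$ is bounded as $N\to\infty$. In the limit,
$J[v(H)]\ge0$ on $(t_1,t_2)$.
\end{lem}
\begin{proof}
At a white vertex in the bulk write $S_kf=\alpha_kf+\beta_kSf$ on its three neighbours. Then
$\beta_k=\tau_k/\tau_2$. By (\ref{exp}), $\alpha_k$ and $\beta_k$ converge uniformly to the real
functions with $u_k=\alpha_k+\beta_ku$. Put $r=Sf/f$. Around a black vertex $b$ the increments satisfy
\begin{equation}\label{contact} d\alpha_k=-r(b)\,d\beta_k,\qquad dH'=r(b)\,dH .\end{equation}
By (\ref{exp}) and the computation made for $T_\zeta$, the function $\alpha_k+i\beta_k$ is a T-map.
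Lemma \ref{la}, applied after adding a large constant, shows that it has locally bounded energy.

Regard the corners $(p,q)$ as the vertices of a tiling. It has a triangle for each white vertex, a
triangle for each hexagon of $G$, and a six-sided cell for each black vertex. Give the corner $(p,q)$
the values $\alpha(p),\beta(p),H(q),H'(q)$. Interpolate linearly, using in each six-sided cell the
mean value at its centre. Then (\ref{contact}) holds in the cell of $b$. Hence the form
\[ \eta=v(H)\sum_k\partial_k\Phi(\beta)\,d\alpha_k-\Phi(\beta)v'(H)\,dH' \]
equals $-r(b)\,d(v(H)\Phi(\beta))$ in that cell. Along a closed path passing through such cells,
summation by parts gives $\oint\eta=\sum v(H)\Phi(\beta)\,\delta r$, the sum being over the corners
passed. At a corner the jump of $r$ is $\delta r=\pm\tau_2(p)c(p,q)$. By the cancellation behind
(\ref{dual}), $\oint\eta$ is thus the total mass between $o$ and the path.

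The form $d\eta$ vanishes in the six-sided cells. In each triangle it has a constant sign, by the
convexity of $v$ and the concavity of $\Phi$, and its integral is the mass of that triangle. So the
integral of $\eta$ over any circle $t\in(t_1,t_2)$ is at least the mass up to $t_1$.

Average over $t$ with a smooth weight and let $N\to\infty$. The coefficients of $\eta$ converge
uniformly, and $d\alpha_k$, $dH'$ converge weakly. By (\ref{conj}) and the Cauchy--Riemann equations
for $u_k$, the limit of $\eta$ is $\Phi_*\,{*dv(H)}-v(H)\,{*d\Phi_*}$ plus an exact form. Both
assertions follow.
\end{proof}

\begin{lem}\label{alt}
At almost every point of the circle $t=0$, the limit of $H$ is zero or the shape $\zeta$ degenerates.
\end{lem}
\begin{proof}
Take $v=H^2$ and $\Phi(\tau)=2\sum\tau_k-|\tau|$. Let $\chi\ge0$ be a Lipschitz function of compact
support on the set of shapes. Suppose that a black vertex $b$ is surrounded by three hexagons, and
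that the three numbers $\sqrt{\Delta}$ on them are the side lengths of a shape. Let $\chi(b)$ be the
value of $\chi$ at that shape. In all other cases put $\chi(b)=0$. Let $\psi_N(b)=\chi(b)H(q_b)$,
where $q_b$ is a face at $b$. On $L$ this converges to $\psi=\chi(\zeta)H$. We claim that $\psi_N$ has
bounded Euclidean energy between $o$ and the circle $t_1$.

Let $b,b'$ lie on a hexagon $q$, with $\chi(b)>0$. The identity in the proof of Lemma \ref{turan} says
that the vector $(\gamma,\beta,\alpha)$ is orthogonal to the vector of the three values of $\Delta$
around $b$. By Heron's formula, the form $\Delta(q)=-\alpha\beta-\beta\gamma-\alpha\gamma$ is positive
definite on this plane, uniformly on the support of $\chi$. So $f^2\le C\Delta(q)$ at all neighbours of
the white vertices of $q$. Each of these vertices has $\Delta(q)$ as a component of $\tau$. The squared
increments of $H$ from $q$ to its neighbours, which have the form $f^2g^2$, are therefore bounded by
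$C$ times the masses of these vertices. If $q$ is adjacent to $o$, this also bounds $H(q)^2$, and hence
$|\psi_N(b)-\psi_N(b')|^2$.

If $q$ is not adjacent to $o$, the three vectors $|c(p,q)|\tau(p)$ have the form $w_1$, $w_2$,
$w_1+w_2$, with $|w_i|\ge c$. Hence
\[ \nu_{\Phi(\tau)}(q)=|w_1|+|w_2|-|w_1+w_2|\ge c\theta^2, \]
where $\theta$ is the angle between $w_1$ and $w_2$. The rows of the matrix
$(\Delta(q+e_i-e_k)/\Delta(q))_{i,k}$ are proportional to these three vectors. Its columns are the
triples that define $\chi$ at the black vertices of $q$. Its diagonal entries equal $1$, and the column
of $b$ has entries comparable to $1$. For small $\theta$ it follows that all entries are comparable to
$1$, and that the columns are parallel up to $C\theta$. Thus
$|\chi(b)-\chi(b')|^2\le C\nu_{\Phi(\tau)}(q)$. The claim now follows from Lemma \ref{mass}.

Since $\psi_N$ vanishes on the boundary of $o$, which is connected and macroscopic, Hardy's inequality
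applies. By Fatou's lemma, in the Euclidean metric,
\[ \int_{\{t<t_1\}}\Big(|\nabla\psi|^2+\frac{\psi^2}{\dist(\cdot,\Lambda_o)^2}\Big)<\infty .\]
Multiply $\psi$ by a cutoff that equals $1$ within distance $\delta$ of $\Lambda_o$ and $0$ beyond
$2\delta$. The Euclidean energy of the product tends to zero with $\delta$. So does its conformal energy,
because the shapes on its support stay in a compact set. By P \ref{ds}, the product equals $\psi$ near
$t=0$. Integrating along the lines of the cylinder shows that $\psi\to0$ along almost every one of them.
The functions $H$ and $u$ have boundary limits almost everywhere, and $\chi$ was arbitrary.
\end{proof}

\noindent{\it Proof of Proposition \ref{bdry}.}
Take $\Phi_*=(\sum_k1/\Im u_k)^{-1}$. It is positive, bounded and superharmonic, and it tends to zero when
the shape degenerates. On any compact set it comes from a function $\Phi$ allowed in Lemma \ref{mass},
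namely an infimum of tangent planes. Let $a>0$ be a regular value of $H$, smaller than the minimum of $H$
on $t=t_0$. Put $V=(H-a)_+$ and $U=\{H>a\}$. Approximating by smooth $v$, Lemma \ref{mass} gives
$J[V](0+)\ge0$. For any nonnegative subharmonic $W$, Green's formula reads
\begin{equation}\label{greenf}
J[W](0+)=J[W](t_0)-\int_{\{0<t<t_0\}}(\Phi_*\Delta W-W\Delta\Phi_*),
\end{equation}
where $\Delta$ is now the Laplacian and both terms under the integral are nonnegative.

Let $V_\e$ be harmonic in $U\cap\{t>\e\}$, equal to $V$ on $t=t_0$, and zero elsewhere. As $\e\to0$ it
increases to a function $V_0\le V$, and $V_0\le Ct$ with $C$ independent of $a$. We have $J[V_\e](0+)=0$.
The part of $\Delta V_\e$ on the circle $t=\e$ is the hitting measure of Brownian excursions from $t=t_0$
that stay in $U$, weighted by $V$. Its total mass is bounded. By Lemma \ref{alt}, $\Phi_*\to0$ along almost
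every excursion that reaches $t=0$ within $U$. So the integral of $\Phi_*$ against this part tends to zero.
The remaining part of $\Delta V_\e$ lies on $\partial U$ and is at most $\Delta V_0$. By (\ref{greenf}),
$J[V_0](0+)\le0$.

The function $W=V-V_0$ is nonnegative and subharmonic, it vanishes on $t=t_0$, and $J[W](0+)\ge0$. If
$W\not\equiv0$, then either $\Delta W\ne0$, or $W$ is harmonic and $\partial_tW<0$ on $t=t_0$. In both cases
(\ref{greenf}) gives $J[W](0+)<0$. Hence $V=V_0$, and $H\le a+Ct$. Let $a\to0$. \qed

\begin{thebibliography}{99}
\small
\bibitem{A} A. Aggarwal, Universality for lozenge tiling local statistics, Ann. of Math. 198 (2023).
\bibitem{ARV} A. Ahn, M. Russkikh, R. Van Peski, Lozenge tilings and the Gaussian free field on a cylinder, arXiv:2105.00551.
\bibitem{BaLR} M. Basok, B. Laslier, M. Russkikh, T-embeddings as stationary measures on T-graphs, arXiv:2610.24180.
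\bibitem{BLR} N. Berestycki, B. Laslier, G. Ray, Dimers and imaginary geometry, Ann. Probab. 48 (2020).
\bibitem{BN} T. Berggren, M. Nicoletti, Gaussian free field and discrete Gaussians in periodic dimer models, arXiv:2502.07241.
\bibitem{BGG} G. Borot, V. Gorin, A. Guionnet, Macroscopic asymptotics in discrete beta-ensembles and random tilings, arXiv:2601.16377.
\bibitem{BG} A. Bufetov, V. Gorin, Fourier transform on high-dimensional unitary groups with applications to random tilings, Duke Math. J. 168 (2019).
\bibitem{CD} D. Chelkak, Z. Deiman, Domino tilings of black-and-white Temperleyan cylinders, arXiv:2601.13332.
\bibitem{CLR} D. Chelkak, B. Laslier, M. Russkikh, Dimer model and holomorphic functions on t-embeddings of planar graphs, arXiv:2001.11871.
\bibitem{CS} M. Chudnovsky, P. Seymour, The roots of the independence polynomial of a clawfree graph, J. Combin. Theory Ser. B 97 (2007).
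\bibitem{CKP} H. Cohn, R. Kenyon, J. Propp, A variational principle for domino tilings, J. Amer. Math. Soc. 14 (2001).
\bibitem{DS} D. De Silva, O. Savin, Minimizers of convex functionals arising in random surfaces, Duke Math. J. 151 (2010).
\bibitem{G} V. Gorin, Lectures on Random Lozenge Tilings, Cambridge University Press, 2021.
\bibitem{H} J. Huang, Height fluctuation for lozenge tilings of polygons, arXiv:2609.04789.
\bibitem{K} R. Kenyon, Height fluctuations in the honeycomb dimer model, Comm. Math. Phys. 281 (2008).
\bibitem{KO} R. Kenyon, A. Okounkov, Limit shapes and the complex Burgers equation, Acta Math. 199 (2007).
\bibitem{KOS} R. Kenyon, A. Okounkov, S. Sheffield, Dimers and amoebae, Ann. of Math. 163 (2006).
\bibitem{KS} R. Kenyon, S. Sheffield, Dimers, tilings and trees, J. Combin. Theory Ser. B 92 (2004).
\bibitem{Ku} N. Kuchumov, A variational principle for domino tilings of multiply-connected domains, preprint, 2021.
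\bibitem{La} B. Laslier, Central limit theorem for lozenge tilings with curved limit shape, arXiv:2102.05544.
\bibitem{LSW} G. Lawler, O. Schramm, W. Werner, Conformal invariance of planar loop-erased random walks and uniform spanning trees, Ann. Probab. 32 (2004).
\bibitem{LP} L. Lov\'asz, M. Plummer, Matching Theory, North-Holland, 1986.
\bibitem{MS} M. Michelen, J. Sahasrabudhe, Central limit theorems and the geometry of polynomials, arXiv:1908.09020.
\bibitem{Ni} M. Nicoletti, Temperleyan domino tilings with holes, preprint, 2025.
\bibitem{P} L. Petrov, Asymptotics of uniformly random lozenge tilings of polygons. Gaussian free field, Ann. Probab. 43 (2015).
\bibitem{RS} B. Rodin, D. Sullivan, The convergence of circle packings to the Riemann mapping, J. Differential Geom. 26 (1987).
\bibitem{Su} H. Suzuki, Convergence of loop erased random walks on a planar graph to a chordal SLE(2) curve, arXiv:1408.0849.
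\bibitem{U} K. Uchiyama, Boundary behaviour of RW's on planar graphs and convergence of LERW to chordal SLE$_2$, arXiv:1705.03224.
\bibitem{YY} A. Yadin, A. Yehudayoff, Loop-erased random walk and Poisson kernel on planar graphs, Ann. Probab. 39 (2011).
\end{thebibliography}
\end{document}
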